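\documentclass{amsart}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\cross}{cr}

\begin{document}
\title{Homeomorphisms of $\R$ with Boundedly Many Fixed Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Suppose that each nontrivial element of a group of increasing homeomorphisms of the line has at most $N$ fixed points. We prove that the group is isomorphic to a group of affine maps, that its action is semiconjugate to an affine action if there is no global fixed point, and that it is conjugate to one if it is minimal. The cases $N=0$ and $N=1$ are the theorems of H\"older and Solodov. The general case was conjectured by Carnevale, who settled $N=2$. We assume neither smoothness nor finite generation. The result follows from a theorem on groups whose graphs cross a bounded number of times, with no restriction on fixed point sets. We give applications to groups acting on the circle, including a Tits alternative and a criterion for a group of diffeomorphisms of finite type to lie in a root subgroup.
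\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

This paper is about groups of homeomorphisms of the line, or of the circle, in which an element is determined by its values at any $N+1$ points. Equivalently, every element other than the identity has at most $N$ fixed points. We then say that the group \emph{has at most $N$ fixed points}.

The basic examples on the circle are the $n$-fold coverings $PSU(1,1)^{(n)}$ of the M\"obius group, with $N=2n$. These are the root subgroups out of which Dalthorp and Pickrell \cite{DP} build more general homeomorphisms. In Subsection 1.2 of their paper they recall the expectation, going back to Ghys \cite{Ghys}, that root subgroups account for the finite dimensional groups of homeomorphisms (see \cite{GM} for closed transitive groups containing a path). A bound on the number of fixed points is a form of finite dimensionality which does not refer to any topology on the group. For groups which fix a point of the circle, that is, for groups acting on the line, the expected model is the stabilizer of a point in $PSU(1,1)$, the affine group. We will show that there is no other.

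\subsection{A Bounded Number of Fixed Points}

For $G\subset Homeo(\R)$, let $G_+$ be the subgroup of increasing elements.

\begin{theorem}\label{main} Let $N\ge 0$, and let $G\subset Homeo(\R)$ be a group with at most $N$ fixed points.

(a) $G_+$ is isomorphic to a subgroup of $Aff_+(\R)$. In particular it is metabelian.

(b) If $G_+$ has no global fixed point, then there are an injective homomorphism $\rho:G\to Aff(\R)$ and a continuous nondecreasing surjection $\pi:\R\to\R$ such that
\begin{equation}\label{semi}\pi\circ g=\rho(g)\circ\pi,\qquad g\in G.\end{equation}

(c) If $G$ is minimal, then $\pi$ is a homeomorphism. Thus $G$ is conjugate to a group of affine maps, and has at most one fixed point.
\end{theorem}

The proof is in Section \ref{proofmain}.

For $N=0$ this is H\"older's theorem, and for $N=1$ it is Solodov's theorem; see \cite{Solodov}, Theorems 6.10 and 6.12 of \cite{Ghys}, and \cite{FF}. Carnevale \cite{Carnevale} obtained the semiconjugacy for $N=2$, by going through the possible configurations of fixed points, and conjectured it for all $N$ (Conjecture 1.4 of \cite{Carnevale}). His conjecture is part (b), applied to each maximal interval without global fixed points.

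For general $N$ the earlier results require differentiability on a closed interval. Akhmedov proved solvability for subgroups of $Diff^{1+\epsilon}_+([0,1])$ in \cite{Akh1}, and part (a) for subgroups of $Diff^1_+([0,1])$ in \cite{Akh2}. In the current version of \cite{Akh2} the case of homeomorphisms is described as a major open problem.

\begin{remark} In part (b) the map $\pi$ need not be injective, and every value of $N$ occurs. Proposition \ref{description} below says exactly what can happen in the fibers of $\pi$.
\end{remark}

\subsection{A Bounded Number of Crossings}

Our argument only counts the places where a graph passes from one side of the diagonal to the other.

\begin{definition} The \emph{crossing number} $\cross(g)$ of $g\in Homeo_+(\R)$ is the supremum of the $m$ for which there are points $x_0<\dots<x_m$ such that the numbers $g(x_j)-x_j$ are nonzero and alternate in sign. We set $\cross(1)=0$.
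\end{definition}

The crossing number is at most the number of fixed points. It can be zero for a nontrivial homeomorphism with infinitely many fixed points.

\begin{theorem}\label{crossings} Suppose that the crossing numbers of the elements of a group $G\subset Homeo_+(\R)$ are bounded. Then for any finitely many elements of the second derived subgroup $G''$, the set of common fixed points is unbounded above and below.
\end{theorem}

The affine group shows that $G''$ cannot be replaced by $G'$.

Call $g$ \emph{tame} if the boundary of $\Fix(g)$ has no accumulation point in $\R$. Real analytic, algebraic and piecewise projective homeomorphisms are tame. Nothing is required at $\pm\infty$.

\begin{theorem}\label{tame} Let $G\subset Homeo_+(\R)$ be a minimal group whose elements are tame. Then either $G$ is conjugate to a subgroup of $Aff_+(\R)$, or the crossing numbers of its elements are unbounded.
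\end{theorem}

So for such a group the supremum of the crossing numbers is $0$, $1$ or $\infty$. Tameness cannot be omitted from Theorem \ref{tame}; see Example \ref{plante}.

\subsection{Homeomorphisms of the Circle}

The direct analogue of Theorem \ref{main} for the circle is false. Kova\v cevi\'c \cite{Kovacevic} constructed minimal groups with at most two fixed points which are not conjugate to M\"obius groups. On the other hand Bonatti, Carnevale and Triestino \cite{BCT} showed that a group with at most $N$ fixed points is conjugate into a root subgroup, provided that it is not locally discrete and preserves no probability measure. Theorem \ref{main} applies to the groups which do preserve a probability measure, and to point stabilizers in all cases.

\begin{corollary}\label{circle} Let $G\subset Homeo_+(S^1)$ have at most $N$ fixed points. The stabilizer of every point is isomorphic to a subgroup of $Aff_+(\R)$. Moreover one of the following holds:

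(a) $G$ contains a nonabelian free group;

(b) $G$ is isomorphic to a group of rotations;

(c) $G$ has a normal subgroup, with finite cyclic quotient, which is isomorphic to a subgroup of $Aff_+(\R)$.
\end{corollary}

As in \cite{DP}, let $FTypeDiff$ be the group generated by all the root subgroups. Its elements are called diffeomorphisms of finite type.

\begin{corollary}\label{finitetype} Suppose that a subgroup $G\subset FTypeDiff$ fixes a point of $S^1$. Then $G$ has at most $N$ fixed points for some $N$ if and only if $G$ is cyclic, or is conjugate in $FTypeDiff$ to a subgroup of some $PSU(1,1)^{(n)}$.
\end{corollary}

\subsection{Ordered Compositions}\label{idea}

The model for our proof is the family of algebraic homeomorphisms
\begin{equation}\label{model}x\mapsto (x^q+\delta)^{1/q},\qquad q \text{ odd},\quad \delta>0.\end{equation}
These are translations conjugated by $x\mapsto x^q$, and they have the same form as the triangular factors of root subgroup elements in Subsection 1.3 of \cite{DP}. The map (\ref{model}) tends to the identity as $\delta\to0$. Near $+\infty$, however, it exceeds every map of this form with a larger $q$, no matter how small $\delta$ is. By composing such maps and their inverses, with decreasing $q$ and very rapidly decreasing $\delta$, one creates a new crossing at each step without disturbing the old ones. This is the familiar way to see that Descartes' rule of signs is sharp.

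Enough of the maps (\ref{model}) lie in the group generated by $F(x)=x^3$, $f(x)=2x$ and $u(x)=x+1$. We will show that the construction can be carried out with \emph{any} three elements which grow at three different rates. Since there are no derivatives, we do not know that the substitutes for (\ref{model}) tend to the identity. We only prove that they, or their inverses, do so along one orbit of $f$, and this turns out to be sufficient.

Several of the ingredients have a history. Ordering a group by its behavior at an endpoint, and then creating fixed points by means of elements close to the identity, is the plan of \cite{Akh1} and \cite{Akh2}, where such elements are obtained from differentiability. Renormalizing one germ by the powers of another is Nakai's method \cite{Nakai} for holomorphic germs. The inequality of Lemma \ref{conjugation} is, in strict form, one of the axioms for Bagayoko's growth order groups \cite{Bagayoko}. The final passage from a solvable group to an affine action is due to Plante \cite{Plante}; we include the short arguments that we need.

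The proof gives no control on the lengths of the words which it produces.

\begin{question} Suppose that $G\subset Homeo_+(\R)$ is finitely generated and not metabelian. How slowly can the largest number of fixed points of a nontrivial element of word length at most $n$ tend to infinity?
\end{question}

\subsection{Plan of the Paper} Section \ref{background} contains standard material on ordered groups. In Section \ref{twolemmas} we study the conjugates of a homeomorphism by a faster one, and in Section \ref{proofcrossings} we use them to prove Theorem \ref{crossings}. Theorems \ref{main} and \ref{tame} are deduced in Sections \ref{proofmain} and \ref{prooftame}. Up to that point the only outside result used is H\"older's theorem on Archimedean groups. The corollaries are proven in Section \ref{proofcircle}.

\subsection{Basic Notation} A subscript $+$ means orientation preserving. $Aff(\R)$ is the group of maps $t\mapsto \lambda t+b$ with $\lambda\ne0$. Products are compositions, $gh=g\circ h$, and $1$ is the identity. $G'$ is the commutator subgroup, and $G$ is metabelian if $G''=\{1\}$. The trivial group counts as cyclic.

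$\Fix(g)$ is the fixed point set of $g$, and $\Fix(H)$ is the set of common fixed points of a set $H$ of homeomorphisms. A group is minimal if all of its orbits are dense. If a subgroup of $Homeo_+(\R)$ has no global fixed point, then each of its orbits is unbounded in both directions, since a finite supremum or infimum would be fixed.

\section{Background}\label{background}

\subsection{Ordered Groups} By an ordered group we mean a group with a total order invariant under both left and right multiplication. Put $|g|=\max(g,g^{-1})$, and write
$$u\ll h\quad\text{if}\quad 1<u \ \text{ and }\ u^m<h \text{ for all } m\ge1.$$
The group is Archimedean if this relation never holds. H\"older's theorem (see \cite{Holder} and Section 2.2 of \cite{Navas}) states that an Archimedean ordered group admits a strictly increasing homomorphism to $(\R,+)$. In particular it is abelian.

\begin{lemma}\label{tworates} An ordered group $\Gamma$ which has no elements with $u\ll f\ll F$ is metabelian.
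\end{lemma}

\begin{proof} Let $B$ consist of $1$ and of all $g$ such that $|g|\ll h$ for some $h\in\Gamma$. This set is convex, and it is closed under conjugation, inversion and squaring. Since $|ab|\le\max(|a|,|b|)^2$, it is a convex normal subgroup. Thus $\Gamma/B$ is an ordered group.

A relation $u\ll f$ in $B$ would extend to a chain $u\ll f\ll F$, so $B$ is Archimedean. A relation $uB\ll hB$ in $\Gamma/B$ would give $u\ll h$ with $u\notin B$, so $\Gamma/B$ is Archimedean. By H\"older's theorem both are abelian.
\end{proof}

\subsection{The Order at Infinity} For $g,h\in Homeo_+(\R)$ write
\begin{align*}
g\preceq h\quad&\text{if}\quad g(x)\le h(x)\text{ for all sufficiently large }x,\\
g< h\quad&\text{if}\quad g(x)< h(x)\text{ for all sufficiently large }x.
\end{align*}
Both relations are transitive and invariant under left and right multiplication. We define $u\ll h$ from $<$ as above. Note that $g<h$ is stronger than `$g\preceq h$ and not $h\preceq g$', because graphs may touch infinitely often without crossing.

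\begin{lemma}\label{order} Suppose that every element of a group $G\subset Homeo_+(\R)$ has finite crossing number. Let $K$ be the set of $g\in G$ for which $\Fix(g)$ is unbounded above.

(a) For $g,h\in G$, we have $g\preceq h$ or $h\preceq g$.

(b) For $k_1,\dots,k_r\in K$, the set $\bigcap_j\Fix(k_j)$ is unbounded above. Hence $K$ is a normal subgroup.

(c) The relation $<$ descends to $G/K$ and makes it an ordered group.
\end{lemma}

\begin{proof} (a) Otherwise $g^{-1}h(x)-x$ takes both signs for arbitrarily large $x$, and $\cross(g^{-1}h)=\infty$.

(b) By (a), there is a $\preceq$-largest element $k$ among the $k_j$ and their inverses. Then $k^{-1}\preceq k_j\preceq k$ for all $j$. So every sufficiently large fixed point of $k$ is fixed by all the $k_j$. It is clear that $K$ is closed under inversion and conjugation.

(c) The set $P=\{g\in G:1<g\}$ is closed under products and conjugation, and $G$ is the disjoint union of $P$, $K$ and $P^{-1}$. Let $p\in P$ and $k\in K$. Then $pk\notin K$. Also $pk\notin P^{-1}$, for otherwise $k=p^{-1}(pk)\in P^{-1}$. Thus $PK=P$, and the image of $P$ is the positive cone of an invariant total order on $G/K$.
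\end{proof}

\subsection{Normal Subgroups Which Act Freely}

\begin{lemma}\label{affine} Suppose that $G\subset Homeo(\R)$ has a normal subgroup $A$ which acts freely and is not cyclic. Then there are a homomorphism $\rho:G\to Aff(\R)$ and a continuous nondecreasing surjection $\pi:\R\to\R$ satisfying (\ref{semi}). Every element of $\ker\rho$ has infinitely many fixed points. If $G$ is minimal, then $\pi$ is a homeomorphism.
\end{lemma}

\begin{proof} The elements of $A$ are increasing and their graphs are disjoint, so $A$ is an ordered group for the pointwise order. It is Archimedean, because $a^m(0)\to\infty$ when $a>1$. Let $\tau:A\to\R$ be a strictly increasing homomorphism. Its image is dense, since $A$ is not cyclic. Define
$$\pi(x)=\sup\{\tau(a):a\in A,\ a(0)\le x\}.$$
This function is finite and nondecreasing, and
\begin{equation}\label{equivariant}\pi(a(x))=\pi(x)+\tau(a),\qquad a\in A.\end{equation}
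Its image is dense, so it is continuous and onto.

Let $\tilde\pi$ be another nondecreasing solution of (\ref{equivariant}). The number $\tilde\pi(x)-\tilde\pi(0)$ is at least $\tau(a)$ when $a(0)\le x$, and at most $\tau(a)$ when $a(0)>x$. By density of $\tau(A)$ it equals $\pi(x)$. So $\pi$ is unique up to an additive constant.

Conjugation by $g\in G$ is a monotone automorphism of $A$. Hence $\tau(gag^{-1})=\lambda(g)\tau(a)$ for a constant $\lambda(g)\neq0$, which is positive if $g$ is increasing and negative if $g$ is decreasing. The function $\lambda(g)^{-1}\pi\circ g$ is then a nondecreasing solution of (\ref{equivariant}). By uniqueness $\pi\circ g=\rho(g)\circ \pi$ for an affine map $\rho(g)$, and $\rho$ is a homomorphism because $\pi$ is onto.

The fibers of $\pi$ are points or compact intervals. An element of $\ker\rho$ preserves each fiber, and so has a fixed point in each. Finally, the union of the interiors of the fibers is a proper open invariant subset of $\R$. It is empty if $G$ is minimal.
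\end{proof}

\section{Conjugation by a Faster Homeomorphism}\label{twolemmas}

In this section $G\subset Homeo_+(\R)$ is a group whose elements have finite crossing numbers, and all homeomorphisms belong to $G$.

\begin{lemma}\label{conjugation} If $u\ll h$, then $h^{-1}uh\preceq u$.
\end{lemma}

\begin{proof} If not, then $hu\preceq uh$, by (a) of Lemma \ref{order}. Choose $x_*$ so that
$$u(x)>x,\qquad h(x)>x,\qquad uh(x)\ge hu(x)\qquad\text{for } x\ge x_*.$$
Both $u$ and $h$ are increasing and map $[x_*,\infty)$ into itself. Therefore, in a word in positive powers of $u$ and $h$, replacing $uh$ by $hu$ cannot increase the value at $x_*$. It follows that
$$u^mh^n(x_*)\ge h^nu^m(x_*),\qquad m,n\ge0.$$
Since $u$ has no fixed point in $[x_*,\infty)$, we can fix $m$ with $u^m(x_*)\ge h(x_*)$. Then
$$u^m(h^n(x_*))\ge h(h^n(x_*))\qquad\text{for all } n\ge 0.$$
But $h^n(x_*)\to\infty$, so this contradicts $u^m<h$.
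\end{proof}

The next lemma takes the place of convergence to the identity.

\begin{lemma}\label{testpoints} Suppose that $u\ll f$. There are a sign $\epsilon\in\{1,-1\}$ and a set $S\subset\R$, unbounded above, such that
$$\lim_{n\to\infty}f^{-n}w^{\epsilon}f^n(x)=x$$
for every $x\in S$ and every $w$ with $1<w\preceq u$.
\end{lemma}

\begin{proof} Put $u_n=f^{-n}uf^n$. By Lemma \ref{conjugation} there is an $x_*$ such that $f(x)>x$, $u(x)>x$ and $u_1(x)\le u(x)$ for $x\ge x_*$. Since $f^n$ maps $[x_*,\infty)$ into itself,
\begin{equation}\label{decreasing}x<u_{n+1}(x)\le u_n(x),\qquad x\ge x_*,\quad n\ge0.\end{equation}

Let $m\ge1$. Because $u^{2m}<f$ and $f^n(x_*)\to\infty$, there is an $n_m$ with $u_{n_m}^{2m}(x_*)<f(x_*)$. The $m$ intervals
$$[u_{n_m}^{2j}(x_*),\,u_{n_m}^{2j+2}(x_*)],\qquad 0\le j<m,$$
have disjoint interiors and lie in $[x_*,f(x_*)]$. Let $[a_m,b_m]$ be a shortest one, and put $y_m=u_{n_m}(a_m)$. Then
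$$x_*\le a_m<y_m<b_m=u_{n_m}(y_m),\qquad b_m-a_m\le \frac{f(x_*)-x_*}{m}.$$
Pass to a subsequence along which $a_m$, $y_m$ and $b_m$ converge to a point $c\ge x_*$, and along which either always $c\le y_m$, or always $c\ge y_m$.

In the first case, (\ref{decreasing}) gives
$$c<u_n(c)\le u_{n_m}(y_m)=b_m,\qquad n\ge n_m.$$
Hence $u_n(c)\to c$, and we take $\epsilon=1$. In the second case $u_n(a_m)\le y_m\le c$ for $n\ge n_m$, so that
$$a_m\le u_n^{-1}(c)<c,\qquad n\ge n_m.$$
Hence $u_n^{-1}(c)\to c$, and we take $\epsilon=-1$.

Let $S=\{f^j(c):j\ge0\}$. This set is unbounded above, and for each $j$
$$u_n^{\epsilon}(f^j(c))=f^j(u_{n+j}^{\epsilon}(c))\to f^j(c)\qquad\text{as } n\to\infty.$$
Finally suppose that $1<w\preceq u$ and $x\in S$. For large $n$ the point $w^{\epsilon}(f^n(x))$ lies between $f^n(x)$ and $u^{\epsilon}(f^n(x))$. So $f^{-n}w^{\epsilon}f^n(x)$ lies between $x$ and $u_n^{\epsilon}(x)$, and it tends to $x$.
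\end{proof}

\section{Crossings: Proof of Theorem \ref{crossings}}\label{proofcrossings}

We now carry out the construction of Subsection \ref{idea}.

\begin{proposition}\label{threerates} Suppose that the elements of $G\subset Homeo_+(\R)$ have finite crossing numbers, and that $G$ contains elements with $u\ll f\ll F$. Then for every $m\ge1$ there is a $g\in G$ with $\cross(g)\ge m$.
\end{proposition}

\begin{proof} Fix $m$, and define
$$w_i=F^{-(m-i)}u^{2^i}F^{m-i},\qquad v_{i,n}=f^{-n}w_if^n,\qquad 0\le i\le m,\quad n\ge1.$$
All of these elements are $>1$, and $F^{-1}w_iF=w_{i-1}^2$ for $i\ge1$. We claim that
\begin{equation}\label{ladder}w_{i-1}<v_{i,n}\preceq w_i\ll f,\qquad 1\le i\le m,\quad n\ge1.\end{equation}
The point is that the lower bound does not depend on $n$.

We use downward induction on $i$, starting from $w_m=u^{2^m}\ll f$. Suppose that $w_i\ll f$. Lemma \ref{conjugation}, with $h=f^n$, gives $v_{i,n}\preceq w_i$. Now let $h=f^{-n}F$. Since $f\ll F$ we have $f<h$, and therefore $v_{i,n}\ll h$. A second application of Lemma \ref{conjugation} gives
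$$w_{i-1}<w_{i-1}^2=F^{-1}w_iF=h^{-1}v_{i,n}h\preceq v_{i,n}.$$
This proves (\ref{ladder}) for $i$, and it shows that $w_{i-1}\ll f$. The claim follows.

Apply Lemma \ref{testpoints} to the pair $w_m\ll f$, obtaining $\epsilon$ and $S$. By (\ref{ladder}) we have $1<w_i\preceq w_m$ for all $i$. Hence
\begin{equation}\label{small}\lim_{n\to\infty}v_{i,n}^{\epsilon}(x)=x,\qquad x\in S,\quad 0\le i\le m.\end{equation}

We will construct $g_0,\dots,g_m\in G$ and points $x_0<\dots<x_m$ of $S$ such that for each $i$:

(i) $1<g_i^{\epsilon}\preceq w_i$;

(ii) for $0\le j\le i$, the number $g_i(x_j)-x_j$ is nonzero and has sign $(-1)^{i-j}\epsilon$.

\noindent Note that (i) forces $g_i(x)-x$ to have sign $\epsilon$ for all large $x$. To begin, take $g_0=w_0^{\epsilon}$ and any sufficiently large $x_0\in S$.

Suppose that $g_{i-1}$ and $x_0,\dots,x_{i-1}$ have been chosen. Put
$$g_i=g_{i-1}^{-1}\,v_{i,n}^{\epsilon},$$
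where $n$ is still to be determined. Write $p=g_{i-1}^{\epsilon}$ and $v=v_{i,n}$. By induction and (\ref{ladder}), $1<p<v\preceq w_i$. The element $g_i^{\epsilon}$ equals $p^{-1}v$ if $\epsilon=1$, and it equals $vp^{-1}$ if $\epsilon=-1$. In both cases $1<g_i^{\epsilon}<v$. Thus (i) holds for every $n$.

For $j<i$, (\ref{small}) and the continuity of $g_{i-1}^{-1}$ show that
$$g_i(x_j)\to g_{i-1}^{-1}(x_j)\qquad\text{as } n\to\infty.$$
The points $g_{i-1}^{-1}(x_j)$ and $g_{i-1}(x_j)$ lie strictly on opposite sides of $x_j$. So we can fix $n$ large enough that (ii) holds for all $j<i$. Having done this, we use (i) to choose $x_i\in S$, with $x_i>x_{i-1}$, so large that $g_i(x_i)-x_i$ has sign $\epsilon$.

This completes the induction, and (ii) gives $\cross(g_m)\ge m$.
\end{proof}

\begin{example} For $F(x)=x^3$, $f(x)=2x$ and $u(x)=x+1$, the factor $v_{i,n}$ is the map (\ref{model}) with $q=3^{m-i}$ and $\delta=2^{i-nq}$.
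\end{example}

\begin{proof}[Proof of Theorem \ref{crossings}] Let $K$ be as in Lemma \ref{order}. Since crossing numbers are bounded, Proposition \ref{threerates} shows that the ordered group $G/K$ has no chain $u\ll f\ll F$. By Lemma \ref{tworates} it is metabelian, that is, $G''\subset K$. By (b) of Lemma \ref{order}, the common fixed point set of finitely many elements of $G''$ is unbounded above. Conjugating $G$ by $x\mapsto -x$, we see that it is also unbounded below.
\end{proof}

\section{Fixed Points: Proof of Theorem \ref{main}}\label{proofmain}

Let $G\subset Homeo(\R)$ have at most $N$ fixed points. The elements of $G_+$ have crossing number at most $N$. By Theorem \ref{crossings} every element of $(G_+)''$ has infinitely many fixed points. Hence $G_+$ is metabelian.

\begin{proof}[Proof of Theorem \ref{main}] We first prove (b) and (c). If $G$ is minimal, then it has no finite orbit, and so $G_+$ has no global fixed point. Thus in both parts $\Fix(G_+)=\emptyset$.

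Let $A=(G_+)'$ if this group is nontrivial, and let $A=G_+$ otherwise. Then $A$ is a nontrivial abelian normal subgroup of $G$. We claim that it acts freely. Suppose that $a\in A$, $a\ne1$, has a fixed point. The finite set $\Fix(a)$ is invariant under $A$, hence is fixed pointwise by $A$. So $\Fix(A)$ is finite and nonempty. It is invariant under $G_+$, hence is fixed pointwise by $G_+$. This contradiction proves the claim.

Suppose that $A$ is cyclic, and let $a$ be the generator which moves points to the right. Every $g\in G_+$ satisfies $gag^{-1}=a$. So $\Fix(g)$ is invariant under $a$, and it is either empty or infinite. In this event all of $G_+$ acts freely, and we replace $A$ by $G_+$.

There are now two cases. If $A$ is not cyclic, then (b) and (c) follow from Lemma \ref{affine}.

Otherwise $G_+$ is generated by one element $a$ with $a(x)>x$ for all $x$. Choose an increasing homeomorphism $\pi_0$ with $\pi_0\circ a=\pi_0+1$. If $G=G_+$, take $\pi=\pi_0$. If there is an $r\in G\setminus G_+$, then $r$ has a fixed point, so $r^2=1$; moreover $ra=a^{-1}r$. The increasing homeomorphism
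$$\pi=\tfrac12(\pi_0-\pi_0\circ r)$$
then satisfies $\pi\circ a=\pi+1$ and $\pi\circ r=-\pi$. Either way $\pi$ conjugates $G$ into $Aff(\R)$. This proves (b) and (c).

For (a) we can suppose that $G_+$ is nontrivial. Let $I$ be a component of $\R\setminus\Fix(G_+)$. The action of $G_+$ on $I\cong\R$ is faithful, has at most $N$ fixed points, and has no global fixed point. So (a) follows from (b).
\end{proof}

Theorem \ref{main} leads to a necessary and sufficient condition.

\begin{proposition}\label{description} A group $G\subset Homeo_+(\R)$ with no global fixed point has at most $N$ fixed points if and only if there are $\rho$ and $\pi$ as in (b) of Theorem \ref{main} with the following property. Whenever $G_t=\{g:\rho(g)(t)=t\}$ is nontrivial, it has at most $N$ common fixed points in $\pi^{-1}(t)$, and it acts freely on the rest of this fiber.
\end{proposition}

\begin{proof} Suppose that $G$ has at most $N$ fixed points. Each $G_t$ is abelian, because $\rho$ is injective. So if $g\in G_t$ is nontrivial, then the finite set $\Fix(g)$ is fixed pointwise by $G_t$. This gives the stated property.

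Conversely, suppose that $g\ne1$ has a fixed point. Then $\rho(g)$ has exactly one fixed point $t$, and $\Fix(g)\subset\pi^{-1}(t)$. The property bounds the size of $\Fix(g)$ by $N$.
\end{proof}

\begin{example} Let $N\ge2$. Start with the group generated by $t\mapsto 2t$ and $t\mapsto t+1$, and replace each dyadic rational by a closed interval, in the manner of Denjoy. The stabilizer of $0$ is cyclic. Let its generator act on the interval over $0$ with exactly $N$ fixed points, endpoints included, and extend equivariantly. The resulting group has at most $N$ fixed points, and the bound is attained.
\end{example}

\section{Tame Homeomorphisms: Proof of Theorem \ref{tame}}\label{prooftame}

\begin{lemma}\label{solvable} If the elements of a group $G\subset Homeo_+(\R)$ are tame and have bounded crossing numbers, then $G$ is solvable.
\end{lemma}

\begin{proof} It suffices to show that every finitely generated subgroup $H\subset G''$ is metabelian. By Theorem \ref{crossings}, each component $I$ of $\R\setminus\Fix(H)$ is bounded. Let $k\in H''$. Apply Theorem \ref{crossings} again, this time to the action of $H$ on $I$. It shows that $k$ has fixed points in $I$ accumulating at both endpoints. Since $k$ is tame, $k|_I$ is the identity outside a compact interval $J\subset I$.

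Suppose that $k$ moves a point $y\in J$. As $H$ has no global fixed point in $I$, there are $h_0,h_1,\ldots\in H$ such that each $h_{j+1}(J)$ lies strictly to the right of $h_j(J)$. The element
$$\prod_{j=0}^m h_jk^{(-1)^j}h_j^{-1}$$
moves the points $h_0(y),\dots,h_m(y)$ in alternating directions. For large $m$ this is impossible. So $k$ is the identity on every $I$, and $k=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tame}] Assume that crossing numbers are bounded. By Lemma \ref{solvable}, $G$ has a nontrivial abelian normal subgroup $A$. Let $A_0$ be the set of elements of $A$ which have a fixed point.

Suppose that $A_0$ contains an element $a\ne1$. The boundary $D$ of $\Fix(a)$ is nonempty, closed, discrete and invariant under $A$. An increasing homeomorphism which preserves $D$ and has a fixed point must fix $D$ pointwise. Hence $D\subset\Fix(A_0)\ne\R$. Since $\Fix(A_0)$ is closed and invariant under $G$, this contradicts minimality. Therefore $A$ acts freely. If $A$ is not cyclic, then Lemma \ref{affine} finishes the proof.

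If $A$ is cyclic, then it is central, as in Section \ref{proofmain}. Every $\Fix(g)$, $g\in G$, is then invariant under $A$. So the group $K$ of Lemma \ref{order} contains every element which has a fixed point. By (b) of that lemma and the compactness of $\R/A$, the set $\Fix(K)$ is nonempty. It is closed and invariant, so it is all of $\R$. Thus $G$ acts freely. Being minimal, $G$ is not cyclic, and we can apply Lemma \ref{affine} with $G$ in place of $A$.
\end{proof}

\begin{example}\label{plante} The following action goes back to Plante \cite{Plante}. Order $\Z[T,T^{-1}]$ by the sign of the leading coefficient. This is a countable dense order without endpoints, so its Dedekind completion is a line. The maps $x\mapsto T^nx+b$, where $n\in\Z$ and $b\in\Z[T,T^{-1}]$, extend to homeomorphisms of this line. The action is minimal, because $T^{-n}x\to0$ for every $x$, and the orbit of $0$ is dense.

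On $\Z[T,T^{-1}]$ the displacement $(T^n-1)x+b$ is monotone in $x$, so crossing numbers are at most one. But $x\mapsto x+1$ fixes the supremum of each of its orbits, and so has infinitely many fixed points. Thus the action is not conjugate to an affine one.
\end{example}

\section{Groups Acting on the Circle}\label{proofcircle}

We use Margulis's theorem \cite{Margulis}: a subgroup of $Homeo_+(S^1)$ which contains no nonabelian free group preserves a Borel probability measure.

\begin{proof}[Proof of Corollary \ref{circle}] The stabilizer of $z$ acts faithfully on $S^1\setminus\{z\}\cong\R$. So the first assertion is part (a) of Theorem \ref{main}.

Suppose that $G$ contains no nonabelian free group, and let $\mu$ be an invariant probability measure. If $\mu$ has an atom, then $G$ has a finite orbit, on which it acts through a finite cyclic group. The kernel of this action fixes a point, and we are in case (c).

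If $\mu$ has no atoms, then its distribution function is a continuous monotone map $S^1\to\R/\Z$ which semiconjugates $G$ to a group of rotations. An element which induces the trivial rotation has a fixed point in every fiber, so it is the identity. This is case (b).
\end{proof}

The last proof depends on two further results. The first is Theorem 1(b) of \cite{DP}, as reformulated in Section 3 of that paper: $FTypeDiff$ is the free product of the groups $PSU(1,1)^{(n)}$, $n\ge1$, amalgamated over the rotation group. The second is the Kurosh theorem for amalgams (Section I.5.5 of \cite{Serre}). It states that a subgroup of an amalgam, which meets every conjugate of the amalgamated subgroup trivially, is a free product of a free group and of subgroups of conjugates of the factors.

\begin{proof}[Proof of Corollary \ref{finitetype}] Since $G$ fixes a point, it is torsion free, and it meets every conjugate of the rotation group trivially. So it has a free product decomposition as above. Suppose that $G$ has at most $N$ fixed points. By Corollary \ref{circle} it is metabelian. A free product of two nontrivial torsion free groups contains a nonabelian free group, so there is at most one nontrivial factor. Thus $G$ is cyclic or is conjugate into a root subgroup.

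Conversely, $PSU(1,1)^{(n)}$ has at most $2n$ fixed points. If $G$ is generated by $g\ne1$, then, because $g$ has a fixed point, all nontrivial powers of $g$ have the same fixed point set. This set is finite, since $g$ is real analytic.
\end{proof}

\end{document}
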